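\documentclass[10pt]{article}
\usepackage{amsmath,amssymb,amsthm}

\newcommand{\R}{\mathbb R}
\newcommand{\Z}{\mathbb Z}
\newcommand{\E}{\mathbb E}
\newcommand{\pp}{\mathbb P}
\newcommand{\qq}{\mathbb Q}
\newcommand{\HH}{\mathcal H}
\newcommand{\CC}{\mathcal C}
\newcommand{\GG}{\mathcal G}
\newcommand{\NN}{\mathcal N}
\newcommand{\RR}{\mathcal R}
\DeclareMathOperator{\Var}{Var}
\DeclareMathOperator{\Ent}{Ent}
\DeclareMathOperator{\osc}{osc}
\DeclareMathOperator{\re}{Re}

\newtheorem{thm}{Theorem}
\newtheorem{lem}{Lemma}
\newtheorem{prop}{Proposition}
\newtheorem{cor}{Corollary}

\begin{document}

\title{Quantitative homogenization of random conductances\\ on arbitrary groups}
\author{Claude}
\date{Autonomous unpublished manuscript}
\maketitle

\begin{abstract}
The optimal rates of homogenization for i.i.d.\ uniformly elliptic conductances are known on $\Z^d$. We show that they do not depend on the geometry of the lattice. On every Cayley graph, the covariance of the corrector is bounded by that of the Gaussian free field, with nearly Gaussian tails, and a stationary corrector exists on every transient group. The effective conductance of every finite network has Gaussian tails on the scale of its own standard deviation. The constants in the upper bounds depend only on the ellipticity. The relaxation of the drift and the error of the approximation by finite quotients are then estimated from the volume growth alone. A matching lower bound on the covariance of the corrector is given for atomless laws.
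\end{abstract}

\section{Introduction}

Put i.i.d.\ conductances with values in $[\kappa^{-1},\kappa]$ on the edges of $\Z^d$. The homogenized matrix of this network can be approximated by that of an $N$-periodic environment. Boivin \cite{Boi} proved exponential tail estimates for this approximation and for the effective conductance of a cube, with variance bounds of order $N^{-\max\{\alpha,d-4+\alpha\}}$ and $N^{2-d}$ respectively, where $\alpha$ is a H\"older exponent. His proofs combine Kesten's martingale method with regularity estimates for the corrector.

The optimal rates have since been found. Following Naddaf and Spencer \cite{NS}, Gloria and Otto \cite{GO11} bounded the moments of the corrector and showed that it is stationary for $d\geq3$. Gloria, Neukamm and Otto \cite{GNO} obtained the decay of the semigroup of the environment, and deduced that the periodic approximation has variance $O(N^{-d})$ and bias $O(N^{-d}\log^dN)$. The variance was also obtained by Rossignol \cite{Ros}. In the continuum, Armstrong, Kuusi and Mourrat \cite{AKM} and Gloria and Otto \cite{GO15} showed that the corrector fluctuates on the scale of the Gaussian free field, with tails $\exp(-ct^s)$ for every $s<2$.

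These estimates of the corrector and of the bias use elliptic regularity, in the form of Meyers' estimate, weighted Green function bounds or large-scale Lipschitz estimates. A general Cayley graph has no volume doubling, no Calder\'on--Zygmund theory and no homogenized equation to compare with. The closest result that we know for general graphs is Rossignol's theorem \cite{Ros} that the Efron--Stein inequality always gives the right order for the variance of an effective resistance. Our purpose is to prove the quantitative estimates with no regularity theory at all.

The main result, theorem \ref{corr}, concerns the corrector $\chi$ on an arbitrary Cayley graph, finite or infinite. For every finitely supported $\psi$ with sum zero,
\[
\pp\Big(\Big|\sum_v\psi(v)\chi(v)\Big|> t\,\langle\psi,\Delta^{-1}\psi\rangle^{1/2}\Big)\leq 2\exp\Big(-\frac{ct^2}{\log^2(2+t)}\Big).
\]
Here $\langle\psi,\Delta^{-1}\psi\rangle$ is the variance of the Gaussian free field tested against $\psi$, and $c$ depends only on $\kappa$. It follows that every transient group carries a stationary corrector. Theorem \ref{lower} gives the reverse variance bound for atomless laws and generic directions, so that transience is then also necessary.

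Theorem \ref{cond} concerns an arbitrary finite network with arbitrary boundary conditions. The effective conductance is sub-Gaussian, with a parameter which is comparable to its variance. On a finite Cayley graph with $n$ vertices, a deviation $t$ of the conductance per vertex has probability at most $2\exp(-cnt^2)$. Even on the tori of \cite{Boi}, $c$ does not depend on the dimension.

Theorems \ref{decay} and \ref{period} concern the bias. If balls of radius $j$ have at least $c_0j^D$ points, the variance of the averaged drift decays like $t^{-1-D/2}$, which is the rate of \cite{GNO} on $\Z^D$. A finite quotient with injectivity radius $R$ then has bias $O(R^{-D}\log^{D/2}R)$. For example, the error made by reducing the Heisenberg group modulo $N$ has exact order $N^{-3/2}$.

The new ingredient is a substitute for Meyers' estimate which gains integrability in probability instead of in space. We replace the conductances by complex ones, distributed on a circle according to harmonic measure, and apply hypercontractivity to each term of the Neumann series. The gain survives conditioning on an event of probability $e^{-h}$, with a loss that is only logarithmic in $h$, so it can be combined with a transportation inequality. Analytic dependence on the conductances is classical \cite{GP}. On $\R^d$, annealed estimates of this kind are derived from spatial regularity in \cite{DO,JO}. We also borrow from Marahrens and Otto \cite{MO} their way of using the logarithmic Sobolev inequality.

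Uniform ellipticity is assumed throughout. We do not know whether the logarithms in theorems \ref{corr} and \ref{period} can be removed in this generality.

\medskip
We use the following notation. The $\ell^2$ norm is $|\cdot|$, and $\langle g,h\rangle=\sum g(e)h(e)$, without complex conjugation. The norm of $L^p(\pp)$ is $\|\cdot\|_p$, and we write $\|\cdot\|_{p,\qq}$ for another measure $\qq$. For $Z\geq0$, $\Ent Z=\E Z\log Z-\E Z\log\E Z$. Unless otherwise stated, $c$ and $C$ are positive constants which depend only on $\kappa$.

\section{The stationary environment}

Let $\Gamma$ be a finite or infinite group with identity $o$ and generators $\gamma_1,\dots,\gamma_d$. The edge set is $E=\Gamma\times\{1,\dots,d\}$, where $(v,i)$ joins $v$ to $v\gamma_i$. Loops and multiple edges are allowed. Let $E_0=\{o\}\times\{1,\dots,d\}$, and let $B(j)$ be the ball of radius $j$ about $o$. Set
\[
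\nabla u(v,i)=u(v\gamma_i)-u(v),\qquad \nabla^*h(v)=\sum_i\big(h(v\gamma_i^{-1},i)-h(v,i)\big),
\]
and $\Delta=\nabla^*\nabla$, $M=\nabla\nabla^*$. A unit vector $\xi\in\R^d$ is fixed, and is identified with the field $\xi(v,i)=\xi_i$. It satisfies $\nabla^*\xi=0$.

Under $\pp$, the conductances $(a(e);e\in E)$ are i.i.d.\ with values in $[\kappa^{-1},\kappa]$. We write
\[
L=\nabla^*a\nabla,\qquad b=1-a/\kappa\in[0,1-\kappa^{-2}].
\]

The group acts on the left on vertices, edges and environments. A random field $h$ is stationary if $h(we,wa)=h(e,a)$ for all $w\in\Gamma$, and stationary functions on $\Gamma$ are defined in the same way. Let $\HH$ be the Hilbert space of stationary fields, with $\|h\|_\HH^2=\sum_{e\in E_0}\E|h(e)|^2$. If $m\geq0$ and $m(we,wf)=m(e,f)$ for all $w$, a change of variables gives the mass transport identity
\begin{equation}\label{mtp}
\sum_{e\in E_0}\sum_{f\in E}m(e,f)=\sum_{f\in E_0}\sum_{e\in E}m(e,f).
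\end{equation}
It also holds when one or both arguments are vertices.

The operators $\nabla$ and $\nabla^*$ are adjoint on the stationary spaces as well as on $\ell^2$. So $M$ is self-adjoint on both $\ell^2(E)$ and $\HH$, with spectrum in $[0,4d]$. On both spaces, $\Pi=1_{(0,\infty)}(M)$ is the orthogonal projection on the closure of the gradients.

\begin{prop}\label{exist}
The field $x=\sum_{k\geq0}(\Pi b)^k\xi$ is the unique element of $\HH$ such that $x-\xi\in\Pi\HH$ and $\nabla^*(ax)=0$. Moreover $\E x=\xi$, and $x=\xi+\nabla\chi$ for a unique random function $\chi$ with $\chi(o)=0$.
\end{prop}

\begin{proof}
The series converges and $x-\xi=\Pi bx$. Since $\Pi\xi=0$, this gives $\Pi(x-bx)=0$, that is $\nabla^*(ax)=0$. Uniqueness follows from ellipticity. Gradients of stationary functions have mean zero and sum to zero along cycles, and both properties pass to limits in $\HH$.
\end{proof}

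The function $\chi$ is the corrector, and the homogenized coefficient in the direction $\xi$ is
\[
A=\sum_{e\in E_0}\E\big[a(e)x(e)^2\big].
\]
For $\Gamma=\Z^d$ these are the usual objects. If $\Gamma$ has $n<\infty$ elements, then $\chi$ is a minimizer in
\begin{equation}\label{adot}
\dot A=\frac1n\min_u\sum_{e\in E}a(e)\big(\xi(e)+\nabla u(e)\big)^2,
\end{equation}
and $A=\E\dot A$.

\section{Complex environments}

Define $r<1$ by $r^2=1-\kappa^{-2}/2$. Given $b$, choose points $\hat b(e)$ on the circle $|z|=r^2$ independently, according to harmonic measure seen from $b(e)$. Let $\qq$ be the law of $\hat b$. It is a product measure. Its marginal $\nu$ has a smooth density with respect to the uniform law, with values between $(4\kappa^2)^{-1}$ and $4\kappa^2$.

By a polynomial of degree at most $k$ we mean a holomorphic polynomial of degree at most $k$ in finitely many variables $b(e)$, or a limit of such polynomials, uniformly on $\{\sup_e|b(e)|\leq r^2\}$. If $F$ is a polynomial, then $F(b)$ is the conditional expectation of $F(\hat b)$ given $b$. Hence
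\begin{equation}\label{jensen}
\E F=\E_\qq F\quad\text{and}\quad\|F\|_p\leq\|F\|_{p,\qq},\qquad p\geq1.
\end{equation}
The advantage of $\qq$ is that it has the good properties of a Gaussian measure, whatever the law of the conductances. The first of them is an inequality of Bonami's type \cite{Bon}.

\begin{lem}\label{hyper}
If $F$ is a polynomial of degree at most $k$ and $p\geq2$, then
\[
\|F\|_{p,\qq}\leq(Cp)^{k/2}\|F\|_{2,\qq}.
\]
\end{lem}

\begin{proof}
We may assume that there are finitely many variables. Let $\varphi_0=1,\varphi_1,\dots$ be the orthonormal polynomials of $\nu$. As the density of $\nu$ is bounded below, $|\varphi_m|\leq C\sqrt{m+1}$ on the circle. For a polynomial $h=\sum c_m\varphi_m$ in one variable and $0<s\leq1/2$, put $J_sh=\sum s^mc_m\varphi_m=c_0+W$. Then $W$ is centered and
\[
|W|^2\leq Cs^2\sum_{m\geq1}|c_m|^2.
\]
The function $t\mapsto\|c_0+tW\|_{p,\nu}^2$ has derivative zero at $0$. By H\"older's inequality, its second derivative is at most $2(p-1)\|W\|_{p,\nu}^2$. So
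\[
\|J_sh\|_{p,\nu}^2\leq|c_0|^2+(p-1)\|W\|_{p,\nu}^2\leq\|h\|_{2,\nu}^2\quad\text{for }s=(Cp)^{-1/2}.
\]
By Minkowski's integral inequality, the tensor powers of $J_s$ are also contractions from $L^2$ to $L^p$ on polynomials. Finally, $F$ is a combination of the orthonormal products $\prod_e\varphi_{m_e}(b(e))$ with $\sum m_e\leq k$. So it is the image of a polynomial of $L^2$ norm at most $s^{-k}\|F\|_{2,\qq}$.
\end{proof}

The next lemma replaces Meyers' estimate.

\begin{lem}\label{meyers}
There is a constant $C_1=C_1(\kappa)\geq4/\log2$ with the following property. Let $h\geq2$, let $\qq'\leq e^h\qq$ be a probability measure, and define $q\in(2,4]$ by
\[
\frac1q+\frac1{C_1\log h}=\frac12.
\]
For $k\geq0$, let $(Y_k(f);f\in E)$ be polynomials of degree at most $k$. Assume that $|Y_k|^2$ has expectation at most $B^2r^{2k}$ under both $\qq$ and $\qq'$. Then
\[
\sum_{k\geq0}\Big(\sum_f\|Y_k(f)\|_{q,\qq'}^2\Big)^{1/2}\leq CB.
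\]
\end{lem}

\begin{proof}
By lemma \ref{hyper},
\[
\|Y_k(f)\|_{4,\qq'}\leq\|Y_k(f)\|_{2h,\qq'}\leq e^{1/2}\|Y_k(f)\|_{2h,\qq}\leq e^{1/2}(Ch)^{k/2}\|Y_k(f)\|_{2,\qq}.
\]
Let $\theta=4/(C_1\log h)$, so that $1/q=(1-\theta)/2+\theta/4$. H\"older's inequality, first in probability and then in $f$, gives
\[
\sum_f\|Y_k(f)\|_{q,\qq'}^2\leq\Big(\sum_f\|Y_k(f)\|_{2,\qq'}^2\Big)^{1-\theta}\Big(\sum_f\|Y_k(f)\|_{4,\qq'}^2\Big)^{\theta}\leq e(Ch)^{k\theta}r^{2k}B^2.
\]
Choose $C_1$ so large that $(Ch)^\theta\leq1/r$ for all $h\geq2$, and sum the square roots.
\end{proof}

We denote by $q_0=q_0(\kappa)>2$ the exponent which corresponds to $h=2$. It will be used with $\qq'=\qq$.

\section{Upper bounds on the tails}

\subsection{Entropy estimates}

Two groups of known inequalities will be used. In the first one, $\osc_fZ$ is the oscillation of $Z$ when $a(f)$ ranges over $[\kappa^{-1},\kappa]$ and the other variables are fixed.

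\medskip\noindent{\bf Entropy estimates I.} {\it Let $Z$ be a bounded function of finitely many independent variables $a(e)\in[\kappa^{-1},\kappa]$. Then
\begin{equation}\label{ls1}
\Ent(Z^2)\leq4\,\E\sum_f(\osc_fZ)^2.
\end{equation}
If $|Z(a')-Z(a)|\leq\sum_ec_e(a)1_{\{a(e)\neq a'(e)\}}$ for all $a$ and $a'$, then for all $t\geq0$,
\begin{equation}\label{marton}
\pp(|Z-\E Z|>t)\leq2\exp\Big(-\frac{t^2}{2\,\E\sum_ec_e^2}\Big).
\end{equation}}

Inequality (\ref{ls1}) is \cite[lemmas 2 and 3]{MO}. Inequality (\ref{marton}) is a consequence of Marton's transportation inequality: apply \cite[theorem 8.6]{BLM} to $Z$ and to $-Z$.

\medskip\noindent{\bf Entropy estimates II.} {\it Restrict $\qq$ to finitely many variables, and let $\partial_f$ be the derivative in the argument of $b(f)$. For every real Lipschitz function $Z$,
\begin{equation}\label{ls2}
\Ent_\qq(Z^2)\leq C\,\E_\qq\sum_f(\partial_fZ)^2.
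\end{equation}
If $\qq'\leq e^h\qq$ is a probability measure, there is a coupling of $b$ with law $\qq'$ and $b'$ with law $\qq$ such that
\begin{equation}\label{t2}
\E|b-b'|^2\leq Ch.
\end{equation}}

Inequality (\ref{ls2}) holds for the uniform law on a circle, and it is stable under bounded perturbations and under products \cite[chap.~5]{Led}. It implies (\ref{t2}) by the theorem of Otto and Villani \cite{OV}, since the relative entropy of $\qq'$ is at most $h$.

The logarithmic Sobolev inequalities enter through the following lemma. Its idea, that the gradient term comes with an arbitrarily small factor, is taken from \cite{MO}.

\begin{lem}\label{reverse}
Let $p\geq3$, and let $X,Y\geq0$ be bounded random variables such that $\Ent(X^t)\leq B\,\E(X+Y)^t$ for $2\leq t\leq p$. For every $\varepsilon>0$ there is a constant $B'=B'(B,p,\varepsilon)$ such that
\[
\|X\|_p\leq B'\|X\|_2+\varepsilon\|Y\|_p.
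\]
\end{lem}

\begin{proof}
We may assume that $\|X\|_p>\varepsilon\|Y\|_p$. For those $t\in[2,p]$ such that $\|X\|_t\geq\|X\|_p/2$,
\[
\frac d{dt}\log\|X\|_t=\frac{\Ent(X^t)}{t^2\,\E X^t}\leq B(2+2/\varepsilon)^p=:B_1.
\]
Hence $\|X\|_{p-\eta}\geq\|X\|_p/2$ for $\eta=\min\{1,B_1^{-1}\log2\}$. On the other hand, $\|X\|_{p-\eta}\leq\|X\|_2^\theta\|X\|_p^{1-\theta}$ for some $\theta=\theta(p,\eta)>0$. Take $B'=2^{1/\theta}$.
\end{proof}

\subsection{Effective conductance of a finite network}

In this subsection only, $E$ is any finite set, $H$ is any subspace of $\R^E$ and $\xi$ is any vector of $\R^E$. Let
\[
\CC(a)=\min_{z\in\xi+H}\sum_ea(e)z(e)^2,
\]
and let $x=x(a)$ be the minimizer. The effective conductance between two sets of vertices of a graph is of this form, with $H$ the gradients of the functions which vanish on both sets. So are $n\dot A$ and the energy of a cube under Dirichlet or mixed boundary conditions.

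\begin{thm}\label{cond}
Let $(a(e);e\in E)$ be independent with values in $[\kappa^{-1},\kappa]$, and let
\[
\sigma^2=\sum_e\big(\E x(e)^2\big)^2.
\]
Then for all $t\geq0$,
\[
\pp(|\CC-\E\CC|>t\sigma)\leq2\exp(-ct^2),
\]
and
\[
c\,\sigma^2\min_e\Var a(e)\leq\Var\CC\leq C\sigma^2.
\]
\end{thm}

For $g\in\R^E$, let $K(a)g$ be the element $z\in H$ such that $az-g\perp H$. The matrix $K=K(a)$ is symmetric, with norm at most $\kappa$.

\begin{lem}\label{change}
Let $a$ and $a'$ be two environments which agree outside a set $S$, with minimizers $x$ and $x'$. Then
\[
x'-x=K(a)(a-a')x',\qquad|x'1_S|\leq C|x1_S|,\qquad|\CC(a')-\CC(a)|\leq C|x1_S|^2.
\]
\end{lem}

\begin{proof}[Proof of lemma \ref{change}]
The first identity holds because $x'-x\in H$, while $ax$ and $a'x'$ are orthogonal to $H$. With $a$ and $a'$ exchanged, it gives $|x'-x|\leq\kappa^2|x1_S|$, and the second claim follows. The same orthogonality gives $\CC(a')-\CC(a)=\langle(a'-a)x',x\rangle$, whence the third.
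\end{proof}

\begin{proof}[Proof of theorem \ref{cond}]
Let $X_e=|x(e)|$ and $Y_e^2=\sum_fK(e,f)^2x(f)^2$. By lemma \ref{change}, $\sum_f(\osc_fX_e)^2\leq CY_e^2$. For $2\leq t\leq4$,
\[
\osc_f(X_e^{t/2})\leq2(X_e+CY_e)^{t/2-1}\osc_fX_e.
\]
So (\ref{ls1}) gives $\Ent(X_e^t)\leq C\,\E(X_e+Y_e)^t$. By lemma \ref{reverse},
\[
\E x(e)^4\leq C(\kappa,\varepsilon)\big(\E x(e)^2\big)^2+8\varepsilon^4\,\E Y_e^4.
\]
The rows and the columns of $K$ have norm at most $\kappa$. By the Cauchy--Schwarz inequality,
\[
\sum_eY_e^4\leq\kappa^2\sum_{e,f}K(e,f)^2x(f)^4\leq\kappa^4\sum_fx(f)^4.
\]
With $\varepsilon=1/(2\kappa)$ we obtain $\E\sum_ex(e)^4\leq C\sigma^2$. By lemma \ref{change}, (\ref{marton}) applies with $c_e=Cx(e)^2$. This proves the tail estimate and the upper bound on the variance.

For the lower bound, which is of the same type as those of \cite{Weh,Ros}, start from
\[
\Var\CC\geq\sum_e\Var\E[\CC\mid a(e)].
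\]
Since $\partial\CC/\partial a(e)=x(e)^2$, lemma \ref{change} with $S=\{e\}$ shows that $\E[\CC\mid a(e)]$ is a function of $a(e)$ whose derivative is at least $c\,\E x(e)^2$ on $[\kappa^{-1},\kappa]$. Its variance is therefore at least $c(\E x(e)^2)^2\Var a(e)$.
\end{proof}

\begin{cor}\label{finite}
On every Cayley graph with $n<\infty$ vertices, for all $t\geq0$,
\[
\pp(|\dot A-\E\dot A|>t)\leq2\exp(-cnt^2)\quad\text{and}\quad\Var\dot A\geq\frac{c\Var a(e)}{dn}.
\]
\end{cor}

\begin{proof}
By stationarity, $\sigma^2=n\sum_{e\in E_0}(\E x(e)^2)^2$. We have $1\leq\|x\|_\HH^2\leq\kappa A\leq\kappa^2$, so $n/d\leq\sigma^2\leq\kappa^4n$.
\end{proof}

\subsection{The corrector field}

We return to a Cayley graph. For $\psi:\Gamma\to\R$ with finite support, let
\[
\GG(\psi)=\lim_{\lambda\downarrow0}\langle\psi,(\lambda+\Delta)^{-1}\psi\rangle.
\]
If $\psi$ has sum zero, then $\psi=\nabla^*g$ for a finitely supported field $g$, and
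\begin{equation}\label{gff}
\langle\psi,\chi\rangle=\langle g,x-\xi\rangle,\qquad\GG(\psi)=\lim_{\lambda\downarrow0}\langle g,M(\lambda+M)^{-1}g\rangle=|\Pi g|^2.
\end{equation}
In particular, $\RR(v)=\GG(1_v-1_o)$ is the wired effective resistance between $o$ and $v$ for unit conductances.

\begin{thm}\label{corr}
On every Cayley graph, for all finitely supported $\psi$ with sum zero and all $p\geq2$,
\[
\|\langle\psi,\chi\rangle\|_p\leq C\sqrt p\,\log p\ \GG(\psi)^{1/2},
\]
where $C$ depends only on $\kappa$.
\end{thm}

The tail estimate stated in the introduction follows by Markov's inequality.

We first work with truncated series. An operator $T$ is called admissible if $T=\tau(M)$ for a complex polynomial $\tau$ such that $|\tau|\leq1/r$ on $[0,4d]$. Then $T$ has finite range, commutes with the action of $\Gamma$ and equals its transpose. Under $\qq$, the operator $Tb$ has norm at most $r$, both on $\ell^2(E)$ and on stationary fields. Put
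\[
x_k=(Tb)^k\xi,\qquad S_m=\sum_{k=0}^mx_k,\qquad K_k=(Tb)^kT.
\]
Each $x_k(e)$ is a polynomial of degree at most $k$ in finitely many variables. The matrix $K_k$ equals its transpose and has norm at most $2r^k$.

\begin{prop}\label{trunc}
For all admissible $T$, all $m\geq0$, $p\geq2$, $e\in E$ and all finitely supported $g$,
\[
\|\langle g,S_m-\E_\qq S_m\rangle\|_{p,\qq}\leq C\sqrt p\,\log p\ |Tg|\quad\text{and}\quad\|S_m(e)\|_{p,\qq}\leq Cp.
\]
\end{prop}

\begin{proof}[Proof of proposition \ref{trunc}]
The underlying measure in this proof is $\qq$.

\smallskip\noindent{\it Step 1. For each $p\geq3$, $\|S_m(e)\|_{p,\qq}\leq C(\kappa,p)$.}
For a stationary field $w$, write $[w]_p^p=\sum_{e\in E_0}\E_\qq|w(e)|^p$. We have
\[
\frac{\partial x_k(e)}{\partial b(f)}=\sum_{i+j=k-1}K_i(e,f)x_j(f).
\]
Let $Y(e)$ be the $\ell^2$ norm of this expression as a function of $f$. Then
\[
Y\leq\sum_{i+j=k-1}Y_{ij},\qquad\text{where }Y_{ij}(e)^2=\sum_f|K_i(e,f)|^2|x_j(f)|^2.
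\]
The rows and the columns of $K_i$ have norm at most $2r^i$. By Jensen's inequality and (\ref{mtp}),
\[
[Y_{ij}]_p^p\leq(2r^i)^{p-2}\sum_{e\in E_0}\sum_f\E_\qq\big[|K_i(e,f)|^2|x_j(f)|^p\big]\leq(2r^i)^p[x_j]_p^p.
\]
By (\ref{ls2}) for $Z=|x_k(e)|^{t/2}$, lemma \ref{reverse} applies to $X=|x_k(e)|$ and $Y(e)$, with $B=Cp^2$. Since $[x_k]_2\leq r^k$, it gives
\[
[x_k]_p\leq B'r^k+2\varepsilon\sum_{i+j=k-1}r^i[x_j]_p.
\]
Take $\varepsilon=(1-r)/4$ and sum over $k\leq m$. This yields $\sum_{k\leq m}[x_k]_p\leq2B'/(1-r)$.

\smallskip\noindent{\it Step 2. Deviations of probability $e^{-h}$ are controlled by moments of order $\log h$.}
Fix $T$ and $m_0$, and let $\mu(p)=\max\|S_m(e)\|_{p,\qq}$, the maximum being over $m\leq m_0$ and $e\in E_0$. Let $m\leq m_0$, $F=\langle g,S_m\rangle$ and $y_i=K_ig$. Then $y_i(f)$ is a polynomial of degree at most $i$, and $|y_i|\leq r^i|Tg|$ everywhere. Summing the identities
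\[
(Tb)^k-(Tb')^k=\sum_{i+j=k-1}(Tb)^iT(b-b')(Tb')^j
\]
over $k\leq m$, we obtain
\begin{equation}\label{diff}
F(b)-F(b')=\sum_{i<m}\sum_fy_i(f,b)\,\big(b(f)-b'(f)\big)\,S_{m-1-i}(f,b').
\end{equation}
Only finitely many variables occur here. Let $h\geq2$, let $G$ be an event determined by these variables with $\qq(G)\geq e^{-h}$, and let $\qq'=\qq(\,\cdot\mid G)$. Couple $b$ and $b'$ as in (\ref{t2}). Note that the last factor in (\ref{diff}) is evaluated in the unconditioned environment $b'$.

Apply H\"older's inequality to each term, with the exponents $q$, $2$ and $C_1\log h$ of lemma \ref{meyers}. Then apply the Cauchy--Schwarz inequality in $f$, and lemma \ref{meyers}. This gives
\begin{align*}
|\E_{\qq'}F-\E_\qq F|&\leq\mu(C_1\log h)\,\big(\E|b-b'|^2\big)^{1/2}\sum_i\Big(\sum_f\|y_i(f)\|_{q,\qq'}^2\Big)^{1/2}\\
&\leq C\sqrt h\,\mu(C_1\log h)\,|Tg|=:\beta(h).
\end{align*}
The event $\{\re(F-\E_\qq F)>\beta(h)\}$ must therefore have probability less than $e^{-h}$, since otherwise we could take it for $G$. The same holds for $-F$ and $\pm\sqrt{-1}\,F$. So
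\begin{equation}\label{quant}
\qq\big(|F-\E_\qq F|>2\beta(h)\big)\leq4e^{-h},\qquad h\geq2.
\end{equation}

\smallskip\noindent{\it Step 3. Conclusion.}
Let $B=\sup_{p\geq2}\mu(p)/p$. It is finite because polynomials are bounded. We have $\beta(h)\leq CB\sqrt h\,\log h\ |Tg|$, and integrating (\ref{quant}) gives
\begin{equation}\label{withB}
\|F-\E_\qq F\|_{p,\qq}\leq CB\sqrt p\,\log p\ |Tg|,\qquad p\geq2.
\end{equation}
For $g=1_e$ we have $|Tg|\leq2$ and $|\E_\qq F|\leq(1-r)^{-1}$. Hence
\[
\mu(p)\leq(1-r)^{-1}+C_2B\sqrt p\,\log p,\qquad C_2=C_2(\kappa).
\]
Choose $p_1=p_1(\kappa)\geq3$ such that $C_2\sqrt p\,\log p\leq p/2$ for all $p\geq p_1$. Then $B\leq\mu(p_1)+(1-r)^{-1}+B/2$. By step 1, $B\leq C$, uniformly in $T$ and $m_0$. Together with (\ref{withB}), this proves both claims.
\end{proof}

\begin{proof}[Proof of theorem \ref{corr}]
By (\ref{jensen}), proposition \ref{trunc} also holds under $\pp$. The operators
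\begin{equation}\label{tj}
T_j=1-\Big(1-\frac M{4d}\Big)^j
\end{equation}
are admissible, and they converge strongly to $\Pi$ on $\ell^2(E)$ and on $\HH$. Let $j\to\infty$ and then $m\to\infty$. Then $S_m\to x$ in $\HH$ and $|T_jg|\to|\Pi g|$. Fatou's lemma and (\ref{gff}) complete the proof.
\end{proof}

\begin{cor}\label{stat}
If $\Gamma$ is transient, there is a stationary function $\phi$ such that $\nabla\phi=\nabla\chi$ and
\[
\|\phi(o)\|_p\leq C\sqrt p\,\log p\ \GG(1_o)^{1/2},\qquad p\geq2.
\]
If $\Gamma$ has $n$ elements, $8\leq n<\infty$, then
\[
\E\max_v|\chi(v)|\leq C\big(\log n\cdot\max_v\RR(v)\big)^{1/2}\log\log n.
\]
\end{cor}

\begin{proof}
Let $P=1-\Delta/(4d)$. The function $\phi_j=\chi-P^j\chi$ is stationary, and $\phi_j(o)=\langle1_o-P^j1_o,\chi\rangle$. Transience means that $\GG(1_o)<\infty$. By the spectral theorem, $\GG(1_o-P^j1_o)\leq\GG(1_o)$, and $\GG(P^j1_o-P^k1_o)\to0$ as $j,k\to\infty$. By theorem \ref{corr}, $\phi_j$ converges in every $L^p$ to a function $\phi$ with the stated bounds. Moreover $\nabla\phi_j=T_j\nabla\chi\to\nabla\chi$.

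For the second claim, use $\E\max|\chi|\leq n^{1/p}\max_v\|\chi(v)\|_p$ with $p=\log n$.
\end{proof}

\section{The periodic approximation}

In this section we assume that, for some $D\geq1$, $c_0>0$ and $R\in\{2,3,\dots\}\cup\{\infty\}$,
\begin{equation}\label{volume}
\operatorname{card}B(j)\geq c_0j^D\quad\text{for all integers }1\leq j\leq R.
\end{equation}
Constants may now depend on $\kappa$, $d$, $D$ and $c_0$. Set
\[
\Phi(t)=t^{-D/2}\ \text{ if }t\leq R^2,\qquad\Phi(t)=R^{1-D}t^{-1/2}\ \text{ if }t\geq R^2.
\]
Then $\Phi$ is decreasing and $t^{D/2}\Phi(t)$ is nondecreasing.

\subsection{Relaxation of the drift}

As in \cite{GNO}, we approach the corrector by a parabolic equation. Let
\[
z_t=e^{-tMa}\xi,\qquad u_t=\nabla^*(az_t),\qquad U(t)=\E u_t(o)^2.
\]
These are stationary, $\partial_tz_t=-\nabla u_t$, $u_t=e^{-tL}u_0$ and $\E u_t(o)=0$. Up to its sign, $u_0$ is the drift in the direction $\xi$ of the walk with jump rates $a$.

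\begin{thm}\label{decay}
Under (\ref{volume}), $U(t)\leq C\Phi(t)/t$ for all $t>0$. In particular, $U(t)\leq Ct^{-1-D/2}$ if $R=\infty$.
\end{thm}

Three lemmas are needed. The first one is a spectral embedding bound of Lyons and Oveis Gharan \cite{LOG}, and we include its short proof. Let $P_\lambda=1_{(0,\lambda]}(\Delta)$ on $\ell^2(\Gamma)$, and $\NN(\lambda)=|P_\lambda1_o|^2$.

\begin{lem}\label{ids}
For all $\lambda>0$, $\NN(\lambda)\leq C\Phi(1/\lambda)$.
\end{lem}

\begin{proof}
Write $\NN=\NN(\lambda)$ and assume that $\NN>0$. By invariance, $P_\lambda(v,v)=\NN$ and
\[
\sum_i|P_\lambda1_v-P_\lambda1_{v\gamma_i}|^2=(\Delta P_\lambda)(o,o)\leq\lambda\NN
\]
for all $v$. Let $j=\lfloor\lambda^{-1/2}\rfloor$. For $v\in B(j)$, the triangle inequality gives $|P_\lambda1_o-P_\lambda1_v|^2\leq\NN$, that is $P_\lambda(o,v)\geq\NN/2$. As $\NN=\sum_vP_\lambda(o,v)^2$, we get $\NN\leq4/\operatorname{card}B(j)$. This is enough if $j\leq4R$.

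Suppose that $j>4R$. We cannot have $B(j)=\Gamma$, because $\sum_vP_\lambda(o,v)=0$ on a finite group. So there is a geodesic of length $j$ from $o$. Along it we find at least $j/(4R)$ disjoint balls of radius $R$ inside $B(j)$. Hence $\operatorname{card}B(j)\geq c_0jR^{D-1}/4$.
\end{proof}

\begin{lem}\label{heat}
Let $k_s=\nabla e^{-sL}1_o$. For all $s>0$,
\[
\sum_f\Big(\|k_s(f)\|_{q_0}^2+s^2\|\partial_sk_s(f)\|_{q_0}^2\Big)\leq C\Phi(s)/s.
\]
\end{lem}

\begin{proof}
First let $a=\kappa(1-\omega b)$, where $b$ has law $\qq$ and $\omega$ is a complex number with $|\omega|=1/r$. Then $|a|\leq2\kappa$ and $\re a\geq c_1$, where $c_1=1-r\leq1/2$. So $\re\langle Lw,\bar w\rangle\geq c_1|\nabla w|^2$, and the numerical range of $L$ lies in a fixed sector of half-angle less than $\pi/2$. It follows that $\|e^{-sL}\|\leq1$ and $\|L^je^{-sL}\|\leq Cs^{-j}$ for $j=1,2$, see \cite[chap.~IX]{Kat}. Therefore
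\begin{equation}\label{smooth}
\|\nabla e^{-sL}\|+s\|\nabla Le^{-sL}\|\leq Cs^{-1/2}.
\end{equation}

Let $P_0$ be the projection on $\ker\Delta$, so that $LP_0=P_0L=0$. Put $X_s=e^{-sL}(1-P_0)$, $w_s=X_s1_o$ and $\eta(s)=\E_\qq|w_s|^2$. By (\ref{mtp}),
\[
\E_\qq|P_\lambda w_s|^2=\E_\qq|X_s^*P_\lambda1_o|^2\leq\NN(\lambda).
\]
Hence, for every $\lambda>0$,
\[
\eta'(s)\leq-2c_1\E_\qq|\nabla w_s|^2\leq-2c_1\lambda\big(\eta(s)-\NN(\lambda)\big).
\]
Choose $\lambda=D/(2c_1s)$. By lemma \ref{ids}, $(s^D\eta(s))'\leq Cs^{D-1}\Phi(s)$, and so $\eta(s)\leq C\Phi(s)$. Since $k_s=\nabla e^{-sL/2}w_{s/2}$ and $\partial_sk_s=-\nabla Le^{-sL/2}w_{s/2}$, (\ref{smooth}) gives
\begin{equation}\label{l2}
\E_\qq\big(|k_s|^2+s^2|\partial_sk_s|^2\big)\leq C\Phi(s)/s.
\end{equation}

Now $k_s(f)$ is an entire function of $\omega$, say $\sum_m\omega^mY_m(f,b)$. Truncating the exponential series shows that $Y_m(f)$ is a polynomial of degree at most $m$. By Cauchy's formula and (\ref{l2}), $\E_\qq|Y_m|^2\leq Cr^{2m}\Phi(s)/s$. Take $\omega=1$, and apply (\ref{jensen}) and lemma \ref{meyers}. This proves the bound for $k_s$, and $\partial_sk_s$ is treated in the same way.
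\end{proof}

\begin{lem}\label{parab}
For all $t>0$, $p\geq2$ and $e\in E$, $\|z_t(e)\|_p\leq Cp$.
\end{lem}

\begin{proof}
On $\HH$, the bounded operator $Ma$ is similar to $a^{1/2}Ma^{1/2}\geq0$. Define $\alpha\in(0,\pi/2)$ by $\cos\alpha=r$. Then
\[
z_t=\frac1{2\pi\sqrt{-1}}\int e^{\lambda t}(\lambda+Ma)^{-1}\xi\,d\lambda,
\]
where the contour consists of the arc $|\lambda|=1/t$, $|\arg\lambda|\leq\pi/2+\alpha$, and of the two radial half-lines which leave its endpoints. Let $T_\lambda=\kappa M(\lambda+\kappa M)^{-1}$. As $\lambda+Ma=(\lambda+\kappa M)(1-T_\lambda b)$ and $M\xi=0$,
\[
(\lambda+Ma)^{-1}\xi=\lambda^{-1}\sum_{k\geq0}(T_\lambda b)^k\xi.
\]
On the contour, $|y/(\lambda+y)|\leq1/r$ for all $y\geq0$. So $T_\lambda$ is a norm limit of admissible operators. By proposition \ref{trunc}, (\ref{jensen}) and Fatou's lemma, the value of the series at $e$ has $L^p$ norm at most $Cp$. Finally, $\int|e^{\lambda t}|\,|d\lambda|/|\lambda|\leq C$.
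\end{proof}

\begin{proof}[Proof of theorem \ref{decay}]
A superscript $f$ will indicate that $a(f)$ has been replaced by an independent copy. By the Efron--Stein inequality,
\[
U(t)\leq\sum_f\E\big(u_t(o)-u_t^f(o)\big)^2.
\]
Let $\delta=a(f)-a^f(f)$. The difference $w_t=u_t-u_t^f$ satisfies
\[
\partial_tw_t+Lw_t=-\delta\,\nabla u_t^f(f)\,\nabla^*1_f,\qquad w_0=\delta\,\xi(f)\,\nabla^*1_f.
\]
Since $(e^{-sL}\nabla^*1_f)(o)=k_s(f)$, Duhamel's formula gives
\[
w_t(o)=\delta\Big(k_t\,\xi-\int_0^tk_s\nabla u_{t-s}^f\,ds\Big),
\]
where all the fields are evaluated at $f$. Let $0<\varepsilon\leq1/4$. We have $\nabla u^f_{t-s}=\partial_sz^f_{t-s}$, and an integration by parts on $[\varepsilon t,t]$ yields
\begin{equation}\label{duhamel}
w_t(o)=\delta\Big(k_{\varepsilon t}\,z^f_{t-\varepsilon t}+\int_{\varepsilon t}^t(\partial_sk_s)\,z^f_{t-s}\,ds-\int_0^{\varepsilon t}k_s\nabla u^f_{t-s}\,ds\Big).
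\end{equation}
We estimate the three terms in the norm $(\sum_f\E|\cdot|^2)^{1/2}$. By H\"older's inequality and lemmas \ref{heat} and \ref{parab}, the first two are bounded by
\[
C\Big(\frac{\Phi(\varepsilon t)}{\varepsilon t}\Big)^{1/2}+C\int_{\varepsilon t}^\infty s^{-3/2}\Phi(s)^{1/2}\,ds\leq C\Big(\frac{\Phi(\varepsilon t)}{\varepsilon t}\Big)^{1/2}.
\]
For the third one, (\ref{mtp}) and (\ref{smooth}), which also holds for real conductances, give
\[
\sum_f\E\big[k_s(f)^2\nabla u^f_{t-s}(f)^2\big]=\sum_{f\in E_0}\E\big[|e^{-sL}\nabla^*1_f|^2\,\nabla u^f_{t-s}(f)^2\big]\leq\frac Cs\|\nabla u_{t-s}\|_\HH^2.
\]
For $s\leq t/4$, the spectral theorem for $L$ on stationary functions shows that $\|\nabla u_{t-s}\|_\HH^2\leq CU(t/2)/t$. So the third term of (\ref{duhamel}) has norm at most $C(\varepsilon U(t/2))^{1/2}$.

With $\Psi(t)=\Phi(t)/t$, we have shown that
\[
U(t)\leq C\varepsilon^{-1-D/2}\Psi(t)+C\varepsilon\,U(t/2).
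\]
The ratio $U/\Psi$ is bounded on each interval $(0,t_1]$, and $\Psi(t/2)\leq2^{1+D/2}\Psi(t)$. Divide by $\Psi(t)$ and take the supremum over such an interval. For $\varepsilon$ small enough the last term is absorbed, and the resulting bound does not depend on $t_1$.
\end{proof}

\subsection{Approximation by finite quotients}

Let $\dot\Gamma$ be a quotient of $\Gamma$ with $n<\infty$ elements, generated by the images of the $\gamma_i$. Give its edges i.i.d.\ conductances with the same law as on $\Gamma$. They lift to a periodic environment on $\Gamma$. Let $\dot A$ be the coefficient (\ref{adot}) of $\dot\Gamma$, and let $A$ be the homogenized coefficient of $\Gamma$.

\begin{thm}\label{period}
Assume that (\ref{volume}) holds for a finite $R$ and that the projection $\Gamma\to\dot\Gamma$ is injective on $B(R)$. Then for all $t\geq0$,
\[
\pp\Big(|\dot A-A|>\frac t{\sqrt n}+C\,\frac{(\log R)^{D/2}}{R^D}\Big)\leq2\exp(-ct^2),
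\]
where $c$ depends only on $\kappa$.
\end{thm}

\begin{proof}
By corollary \ref{finite}, it suffices to bound $|\E\dot A-A|$. Both numbers lie in $[0,\kappa]$, so we may assume that $R$ is large.

By the spectral theorem for $a^{1/2}Ma^{1/2}$, $z_t$ converges in $\HH$ to a field $z$ such that $Maz=0$. As $z_t-\xi\in\Pi\HH$, proposition \ref{exist} shows that $z=x$. Therefore
\[
A=(a\xi,x)_\HH=\E a(e)-\int_0^\infty\E[u_0(o)u_t(o)]\,dt=\E a(e)-\int_0^\infty U(t/2)\,dt.
\]
The same formula expresses $\E\dot A$ through the function $\dot U$ of $\dot\Gamma$. Both groups satisfy (\ref{volume}). By theorem \ref{decay}, for $0<t_0\leq R^2$,
\begin{equation}\label{split}
|\E\dot A-A|\leq\int_0^{t_0}|U(t/2)-\dot U(t/2)|\,dt+Ct_0^{-D/2}.
\end{equation}

Now $U(t/2)$ and $\dot U(t/2)$ are the integrals of $e^{-t\lambda}$ against the spectral measures of $u_0$ for $L$ on the two groups. These measures are carried by $[0,4d\kappa]$ and have mass at most $C$. Their moments of order $m\leq R-1$ coincide. Indeed, $u_0(o)(L^mu_0)(o)$ only involves the conductances $a(v,i)$ with $v\in B(m+1)$, and these are i.i.d.\ in the periodic environment too.

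We approximate $e^{-t\lambda}$ by Chebyshev polynomials, as Carne does in \cite{Car}. Write $\lambda=2d\kappa(1-\cos\theta)$, and let $W$ be the position at time $2d\kappa t$ of a simple random walk on $\Z$ which jumps at rate one. Then $e^{-t\lambda}=\E\cos(W\theta)$. The contribution of $\{|W|\leq R-1\}$ is a polynomial in $\lambda$ of degree at most $R-1$. By Bernstein's inequality,
\[
|U(t/2)-\dot U(t/2)|\leq C\,\pp(|W|\geq R)\leq C\exp\Big(-\frac{R^2}{4d\kappa t+R}\Big).
\]
Take $t_0=c_2R^2/\log R$ with $c_2$ small. The last bound is then at most $CR^{-D-2}$ for $t\leq t_0$, and (\ref{split}) gives the result.
\end{proof}

\noindent{\bf Remark.} For the discrete Heisenberg group and its reduction modulo $N$, we have $D=4$ and $n=N^3$, and $R$ can be taken of order $\sqrt N$. The bias is $O(N^{-2}\log^2N)$. If the conductances are not constant, corollary \ref{finite} then shows that $\|\dot A-A\|_2$ has exact order $N^{-3/2}$. On a group of superpolynomial growth, (\ref{volume}) holds for every $D$, and the bias is smaller than every negative power of $R$.

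\section{A lower bound for the corrector}

We finish by showing that the scale in theorem \ref{corr} is the right one.

\begin{thm}\label{lower}
Assume that the law of the conductances has no atom and that $\xi_i\neq0$ for all $i$. There is a constant $c_*>0$, which depends on the Cayley graph, the law and $\xi$, such that for all finitely supported $\psi$ with sum zero,
\[
c_*\,\GG(\psi)\leq\Var\langle\psi,\chi\rangle\leq C\,\GG(\psi).
\]
In particular $\Var\chi(v)$ is comparable to $\RR(v)$. If $\Gamma$ is infinite, $\nabla\chi$ is the gradient of a square integrable stationary function if and only if $\Gamma$ is transient.
\end{thm}

\begin{proof}
Write $\psi=\nabla^*g$ and $F=\langle g,x\rangle$. On $\ell^2(E)$, let $K=(1-\Pi b)^{-1}\Pi$ and $y=Kg$. We have
\begin{equation}\label{ybounds}
|y|\geq\tfrac12|\Pi g|\quad\text{and}\quad\sum_f\|y(f)\|_{q_0}^2\leq C|\Pi g|^2.
\end{equation}
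The first bound holds because $(1-\Pi b)y=\Pi g$. For the second one, apply lemma \ref{meyers} to $Y_k=(T_jb)^kT_jg$, with $T_j$ as in (\ref{tj}), and then use (\ref{jensen}) and Fatou's lemma.

As before, a superscript $f$ indicates that the edge $f$ is resampled. Let $\delta_f=b^f(f)-b(f)$. Take $T=T_j$ and $b'=b^f$ in (\ref{diff}), and let $j\to\infty$, then $m\to\infty$. We obtain
\begin{equation}\label{one}
F^f-F=y(f)\,\delta_f\,x^f(f)\quad\text{a.s.}
\end{equation}
This identity holds for every finitely supported $g$.

We claim that $x(e)\neq0$ a.s.\ for every $e$. Using (\ref{one}) for $g=1_e$ and for $g=1_f$, we find
\[
\big(1-\delta_fK(f,f)\big)x^f(e)=\big(1-\delta_fK(f,f)\big)x(e)+\delta_fK(e,f)x(f).
\]
Given $b$, if $x(e)\neq0$, the right side vanishes for at most one value of $\delta_f$. Since there is no atom, $x^f(e)\neq0$ a.s.\ on $\{x(e)\neq0\}$, and the converse holds by symmetry. By the Efron--Stein inequality, the indicator of $\{x(e)\neq0\}$ is a.s.\ constant. As $\E x(e)=\xi(e)\neq0$, the claim follows.

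Thus $V_f=|\delta_fx^f(f)|$ is a.s.\ positive, and it has one of $d$ possible laws. Given $\varepsilon>0$, choose $\beta>0$ such that $\pp(V_f\leq\beta)\leq\varepsilon$ for all $f$. By (\ref{one}), H\"older's inequality and (\ref{ybounds}), for $\varepsilon$ small enough,
\begin{equation}\label{infl}
\sum_f\E(F^f-F)^2\geq\beta^2\Big(\E|y|^2-\varepsilon^{1-2/q_0}\sum_f\|y(f)\|_{q_0}^2\Big)\geq\frac{\beta^2}8|\Pi g|^2.
\end{equation}

To pass from (\ref{infl}) to the variance, we show that $F$ is concentrated on the low levels of its Efron--Stein decomposition, as Rossignol \cite{Ros} did for effective resistances. Let $W_l$ be the squared norm of the component of level $l$. Then $\Var F=\sum_{l\geq1}W_l$, and the left side of (\ref{infl}) equals $2\sum_llW_l$. We have $F=\sum_kF_k$, where $F_k=\langle g,(\Pi b)^k\xi\rangle$ is a limit in $L^2$ of polynomials of degree at most $k$. So $F_k$ has no component of level greater than $k$.

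The operators $\omega T_j$ with $|\omega|=1/r$ are admissible. Proposition \ref{trunc}, (\ref{jensen}) and Cauchy's formula in $\omega$ give, in the limit $j\to\infty$, $\Var F_k\leq Cr^{2k}|\Pi g|^2$. Hence $W_l\leq Cr^{2l}|\Pi g|^2$ for $l\geq1$. Choose $l_0$, depending only on $\kappa$ and $\beta$, such that $\sum_{l>l_0}lW_l\leq\beta^2|\Pi g|^2/32$. Then (\ref{infl}) gives
\[
\Var F\geq\frac1{l_0}\sum_{l\leq l_0}lW_l\geq\frac{\beta^2}{32\,l_0}\,\GG(\psi).
\]
The upper bound is contained in theorem \ref{corr}.

Finally, if $\Gamma$ is infinite and recurrent, then $\RR(v)\to\infty$ as $v\to\infty$. So $\Var\chi(v)$ is unbounded, and there is no square integrable stationary corrector. The transient case is corollary \ref{stat}.
\end{proof}

\end{document}
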